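\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{claim}[lemma]{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\boxdot$}}{\end{proof}}

\title{Decomposing arrays into full transversals: the optimal constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1991, Erd\H{o}s and Spencer proved that an $n\times n$ array has a full transversal if no symbol occurs in it more than $(n-1)/16$ times. In 1995, Alon, Spencer and Tetali showed that the whole array can be partitioned into full transversals if $n$ is a power of $2$ and no symbol occurs more than $cn$ times, for some small constant $c>0$. In 2019, Pokrovskiy and Sudakov asked whether $(1-o(1))n$ occurrences can be allowed if only one transversal is wanted.

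We determine the optimal constant in the partition problem. For every $\eps>0$ and every large $n$, each $n\times n$ array in which no symbol occurs more than $(1-\eps)n$ times can be partitioned into $n$ full transversals.
\end{abstract}

\section{Introduction}

Call an $n\times n$ array of symbols \emph{$b$-bounded} if no symbol occupies more than $b$ cells. Symbols may be repeated freely within rows and columns. A \emph{transversal} is a set of cells with distinct rows, distinct columns and distinct symbols, and it is \emph{full} if it has $n$ cells. A \emph{decomposition} of the array is a partition of its cells into $n$ full transversals. A Latin square has a decomposition exactly when it has an orthogonal mate, so the study of decompositions goes back to Euler.

In 1975, Stein~\cite{Stein} suggested that boundedness alone should force large transversals. Erd\H{o}s and Spencer~\cite{ES} introduced the lopsided local lemma to show that $(n-1)/16$-bounded arrays have a full transversal, and Bissacot, Fern\'andez, Procacci and Scoppola~\cite{BFPS} raised the constant to $27/256$. Alon, Spencer and Tetali~\cite{AST} proved that, for some small $c>0$, every $cn$-bounded array has a decomposition when $n$ is a power of $2$. Their work left open both the case of general $n$ and the best value of $c$. Pokrovskiy and Sudakov~\cite{PS} asked for the best constant for a single full transversal, and suggested that it is $1-o(1)$.

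Two approximate decomposition theorems are known near this value. Montgomery, Pokrovskiy and Sudakov~\cite{MPS} found $(1-o(1))n$ disjoint full transversals in $(1-o(1))n$-bounded arrays in which no symbol is repeated in a row or column. Chakraborti, Christoph, Hunter, Montgomery and Petrov~\cite{CCHMP} allowed arbitrary repetitions. They found $(1-o(1))n$ disjoint transversals of size $(1-o(1))n$ in any array where each symbol occurs exactly $n$ times. We build on their method to obtain an exact decomposition.

\begin{theorem}\label{thm:main}
For each $\eps>0$ there is some $n_0$ such that, for $n\geq n_0$, every $(1-\eps)n$-bounded $n\times n$ array can be partitioned into $n$ full transversals.
\end{theorem}

The constant is optimal, since a symbol with $n+1$ cells rules out a decomposition. Moreover, padding the squares of \cite{CCHMP} that have no transversal of size $n-\Omega(\sqrt n)$, in the way described in~\cite{PS}, gives $(n-\Omega(\sqrt n))$-bounded arrays with no full transversal at all. This prompts the following.

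\begin{question}
Is there a constant $C$ such that every $(n-C\sqrt n)$-bounded $n\times n$ array has a decomposition?
\end{question}

The triples (row, column, symbol) of an array form a $3$-uniform hypergraph, and Theorem~\ref{thm:main} says that its chromatic index is exactly $n$. Here a symbol may have codegree linear in $n$ with a row or a column, so the semi-random method does not apply directly. The key idea of~\cite{CCHMP} is to collect the repeated symbols into blocks, and to select blocks by a random matching with little dependence. After this, each symbol is either confined to one row or column or has small codegrees. We use the same reduction, in a form robust enough for an exact result.

In Section~\ref{sec:sketch}, we sketch the proof in a special case. In Section~\ref{sec:light}, we prove a decomposition theorem for small codegrees. In Section~\ref{sec:heavy}, we carry out the reduction and prove Theorem~\ref{thm:main}.

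\section{Proof sketch: arrays in which each row has few symbols}\label{sec:sketch}

Suppose each row is a union of a few large \emph{blocks}, each filled with one symbol. Represent a block $B$ by an edge of weight $|B|/n$ between its row and its symbol. This is a fractional matching in which rows have weight $1$ and symbols have weight at most $1-\eps$. As in~\cite{CCHMP}, round it to a random matching $M$ with little dependence, and keep only the selected blocks. Weight their cells so that all rows have the same total. The columns then have almost equal totals, and retained cells in different rows have different symbols. Call the result a \emph{frame}. The average frame is uniform, so most of the array can be split into subarrays sampled from frames. There are three obstacles to an exact decomposition.

First, $M$ must cover every row. The algorithm in~\cite{CCHMP} repeatedly exchanges two matchings along the components of their union, cutting long components, and it loses some rows. We work instead with hard-core distributions, which these exchanges preserve and for which alternating paths are already short. We then use the slack at the symbols to cover the missing rows.

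Second, a frame must be well connected. If every row has one symbol in its left half and another in its right half, then the frame has a full transversal only when exactly $n/2$ rows choose the left. We therefore give some rows a second block. Two prescribed blocks cannot always be given together, as their symbols may be the only two in some other row. However, exchanging along alternating paths yields a triangle inequality, which shows that enough pairs can be.

Third, some cells are left over. We set aside one frame in advance and complete these cells to transversals inside it. If the symbol of a leftover cell belongs to a row of this frame, that row must move to another block. This displaces another row, and so on. These chains are short and well spread, so cells for them can be reserved beforehand.

In general there are also blocks in columns, and cells in no block. A frame is then a sparse expander in which symbols still conflict, but with small codegrees. We deal with such graphs first.

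\paragraph{Conventions.}
We view an array as a copy of $K_{n,n}$ with a symbol on each edge. Its vertices, the rows and columns, are called \emph{lines}, and full transversals are rainbow perfect matchings. Throughout, $0<\eps\leq 1/10$ is fixed, implicit constants may depend on $\eps$, and $n$ is large. An event holds \emph{with high probability} if it fails with probability $n^{-\omega(1)}$.

A function $\eta(n)>0$ is \emph{negligible} if $\eta=(\log n)^{-\omega(1)}$. We write $\eta\ll\zeta$ if both are negligible and $\eta\leq\zeta^C$ for a sufficiently large constant $C$. Positive powers of negligible functions are negligible, so a hierarchy of any fixed length can be chosen above a given $\eta$.

Besides the usual inequalities of Chernoff, Azuma and McDiarmid, we use the following form of Chernoff's bound. If indicators $I_i$ satisfy $\E\prod_{i\in A}I_i\leq\prod_{i\in A}p_i$ for all $A$, and $w_i\in[0,b]$, then
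\begin{equation}\label{eq:chernoff}
\P\Big(\sum w_iI_i\geq t\Big)\leq 2^{-t/b}\qquad\text{for all }t\geq 6\sum w_ip_i.
\end{equation}

\section{Decomposing expanders with small codegrees}\label{sec:light}

For a (weighted) bipartite graph $H$, let $\sigma_2(H)$ be the second largest singular value of its biadjacency matrix. A nonempty graph $H\subset K_{n,n}$ with symbols on its edges is a \emph{$(d,\eta,\kappa)$-expander} if
\begin{itemize}
\item all its degrees are $(1\pm\eta)d$, and $\sigma_2(H)\leq(1-(\log n)^{-O(1)})d$, and
\item each symbol is on at most $\kappa d$ edges, and on at most $\eta d$ edges at any one vertex.
\end{itemize}
Note that this forces $\eta d\geq1$. We say $H$ is \emph{balanced} if it has equally many rows and columns. Deleting vertices does not increase $\sigma_2$, and adding or deleting a graph with maximum degree $\Delta$ changes $\sigma_2$ by at most $\Delta$. Hence the bound on $\sigma_2$ survives any change that affects a negligible proportion of the edges at each remaining vertex. We use this without further comment.

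\begin{theorem}\label{thm:light}
If $\eta$ is negligible, then every $d$-regular $(d,\eta,1-\eps)$-expander can be decomposed into rainbow perfect matchings.
\end{theorem}

We need three tools. Haxell's theorem~\cite{Haxell} says that if the vertices of a graph with maximum degree at most $\Delta\geq 1$ are partitioned into sets of size at least $2\Delta$, then some independent set meets every part. The matrix Bernstein inequality~\cite{Tropp} concerns independent mean-zero matrices $X_i$ with at most $n$ rows and columns. If $\|X_i\|\leq b$, and both $\|\sum\E X_iX_i^T\|$ and $\|\sum\E X_i^TX_i\|$ are at most $v$, then
\[
\P\Big(\Big\|\sum X_i\Big\|\geq t\Big)\leq 2n\exp\Big(-\frac{t^2}{2v+2bt/3}\Big).
\]
The third tool is a special case of a theorem of Ehard, Glock and Joos~\cite{EGJ}.

\begin{theorem}\label{thm:EGJ}
Let $\alpha=1/1600$ and let $\Delta$ be large. Let $\mathcal H$ be a $4$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\alpha^2})$ edges. Take at most $\exp(\Delta^{\alpha^2})$ functions $w:E(\mathcal H)\to[0,\infty)$, each with $w(E(\mathcal H))\geq\Delta^{3/2}\max w$. Then some matching $\mathcal M$ has $w(\mathcal M)=(1\pm\Delta^{-\alpha})w(E(\mathcal H))/\Delta$ for all of them.
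\end{theorem}

\begin{corollary}\label{cor:nibble}
Let $\eta\ll\zeta$. Let $\mathcal H$ be a $4$-uniform hypergraph with at most $n^4$ vertices, degrees at most $(1+\eta)\Delta$, and codegrees at most $\eta\Delta$. Take at most $n^4$ functions $a:V(\mathcal H)\to[0,\eta]$, each with sum at most $3$ and supported on vertices of degree at least $(1-\eta)\Delta$. Then there is a matching whose uncovered vertices have $a$-weight at most $\zeta$ for every $a$.
\end{corollary}
\begin{proof}
Discard the functions with sum below $\eta^{1/3}$, and keep each edge with probability $1/(\eta\Delta)$. With high probability, all degrees become at most $\Delta'=(1+\eta^{1/3})/\eta$, those in the supports are at least $(1-\eta^{1/3})/\eta$, and all codegrees are at most $\log^2n$. Apply Theorem~\ref{thm:EGJ} with $\Delta'$ and the functions $w_a(h)=\sum_{v\in h}a(v)\leq4\eta$. The matching covers all but $O(\eta^{\alpha})$ of the weight of each $a$.
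\end{proof}

\subsection{Random subgraphs and regular subgraphs}

\begin{lemma}\label{lem:sample}
Let $\eta$ be negligible and let $H$ be a $(d,\eta,1)$-expander. Let $H'\subset H$ be random, containing each edge with probability $p$, where the edge sets of different symbols are sampled independently. Independently, choose uniformly random sets $R'$ and $C'$ containing a proportion $q$ (up to rounding) of the rows and of the columns. Then, with high probability,
\begin{enumerate}[label=\textup{(\roman*)}]
\item in $H'$, each row has $pqd\pm\eta^{1/5}d$ neighbours in $C'$, and likewise each column in $R'$,
\item $\sigma_2(H'[R',C'])\leq pq\,\sigma_2(H)+\eta^{1/5}d$, and
\item a symbol with $j$ edges in $H$ has at most $q^2j+\eta^{1/5}d$ edges in $H[R',C']$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each vertex class has size at least $1/(2\eta)$. So, with high probability, $R'$ and $C'$ can be sandwiched between binomial random sets of densities $q\pm\eta^{1/3}$ (truncated to $[0,1]$). By monotonicity it suffices to treat such sets, with errors $o(\eta^{1/5}d)$. Then (i) and (iii) follow from McDiarmid's inequality, as the squared influences of the symbols and vertices sum to $O(\eta d^2)$.

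For (ii), let $A$ and $A'$ be the biadjacency matrices of $H$ and $H'$. The matrix $A'-pA$ is a sum of independent terms, one for each symbol, for which we can take $b=\eta d$ and $v=2\eta d^2$. Hence $\sigma_2(H')\leq p\sigma_2(H)+\eta^{1/3}d$ with high probability. Subtract from $A'$ its top singular component, to get a matrix $B$ of norm $\sigma_2(H')$. Its rows and columns have squared length at most $2d\leq2\eta d^2$. Apply the matrix Bernstein inequality to the sum of $uu^T$ over the sampled rows $u$ of $B$. This shows that sampling rows with density $q$ leaves a matrix of squared norm at most $q\|B\|^2+O(\eta^{1/2}d^2\log n)$. Repeating this for the columns gives (ii).
\end{proof}

\begin{lemma}\label{lem:factor}
Let $\eta$ be negligible, and let $H$ be a balanced bipartite graph with degrees $(1\pm\eta)d$ and $\sigma_2(H)\leq(1-(\log n)^{-O(1)})d$. Let $b(v)=(1/2\pm\eta)d$, $v\in V(H)$, be integers with the same sum over each class. Then $H$ has a spanning subgraph with degrees $b(v)$.
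\end{lemma}
\begin{proof}
Give each edge weight $1/2$. To correct the degrees, we need a flow with capacity $1/2$ in either direction on each edge, and with supplies and demands that are at most $2\eta d$ and have equal totals. By the easy direction of Cheeger's inequality, each set $U$ of at most half the vertices has at least $(\log n)^{-O(1)}d|U|\geq4\eta d|U|$ edges leaving it. So the flow exists by the max-flow min-cut theorem. This gives a fractional subgraph with the required degrees, and hence an integral one as $H$ is bipartite.
\end{proof}

\begin{corollary}\label{cor:regular}
Let $\eta\ll\zeta$ and let $H$ be a balanced $(d,\eta,1)$-expander. Let $R$ be a bipartite graph on the same classes, edge-disjoint from $H$, with maximum degree at most $\eta d$. Then $H\cup R$ can be made regular by deleting at most $\zeta d$ edges of $H$ at each vertex.
\end{corollary}
\begin{proof}
Take $H'\subset H$ from Lemma~\ref{lem:sample} with $p=\zeta/2$ and $q=1$. Apply Lemma~\ref{lem:factor} to $H'$ with $b(v)=\lfloor(1-\zeta/4)d\rfloor-d_{(H-H')\cup R}(v)=\zeta d/4\pm4\eta^{1/5}d$, and delete the rest of $H'$.
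\end{proof}

We can now treat the case where all symbols are rare. As in~\cite{AST}, we split repeatedly.

\begin{lemma}\label{lem:rare}
If $\eta$ is negligible, then every $d$-regular $(d,\eta,\eta)$-expander can be decomposed into rainbow perfect matchings.
\end{lemma}
\begin{proof}
Let $\beta=\eta^{1/10}$. We first show how to split a $D$-regular $(D,20\eta,20\eta)$-expander $H$ into four. Independently for each symbol, label its $j$ edges by $u+i/j\pmod 1$, $i\in[j]$, where $u$ is uniform in $[0,1)$. Lemma~\ref{lem:sample} applies to the edges with labels in any given interval.

For each $a\in[3]$, take the edges with labels below $a/4-\beta$. Use Lemma~\ref{lem:factor} on the edges with labels in $[a/4-\beta,a/4+\beta)$ to extend them to an $\lfloor aD/4\rfloor$-regular graph $H_a$. The four differences in the chain $\emptyset\subset H_1\subset H_2\subset H_3\subset H$ are regular, with degree $D/4\pm1$. In each, a symbol that had $j$ edges has at most $\lceil(1/4+2\beta)j\rceil$. Each differs in $O(\beta D)$ edges at every vertex from the graph given by an interval of length $1/4$. Thus the ratio of $\sigma_2$ to the degree grows by $O(\beta)$.

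Iterate this, starting from the given graph. After $i\leq\log n$ rounds, the degrees are at least $4^{-i}d-2$, each symbol has fewer than $2\cdot4^{-i}\eta d+2$ edges in each graph, and the loss in expansion is negligible. So we can continue as long as $4^{-i}\eta d\geq1/4$. When $4^{-i}\eta d$ is first at most $1$, each symbol has at most $3$ edges, and one more round makes all the graphs rainbow. As they are regular, K\"onig's theorem finishes the proof.
\end{proof}

\subsection{Almost decomposing and covering}

We next cover almost all the edges. As in~\cite{MPS}, we complete the matchings from the nibble using reserved symbols.

\begin{lemma}\label{lem:almost}
Let $\eta\ll\zeta$ and let $H$ be a balanced $(d,\eta,1-\eps)$-expander. Then there are edge-disjoint rainbow perfect matchings in $H$ that leave uncovered at most $\zeta d$ edges at each vertex and at most $\zeta d$ edges with each symbol. In particular, $H$ has a rainbow perfect matching.
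\end{lemma}
\begin{proof}
Take $\eta\ll\eta_1\ll\eta_2\ll1/m\ll\zeta$ with $m\in\mathbb N$. Let $p=m^{-1/2}$, $b=\lceil4/\eps\rceil$ and $d'=pd/(bm)$. Place each edge in $Q_0$, $Q_1$ or $Q_2$ with probabilities $1-2p$, $p$ and $p$. Place each symbol in a uniformly random class $S_l$, $l\in\mathbb Z_b$. Take random equitable partitions $R_1,\dots,R_m$ of the rows and $C_1,\dots,C_m$ of the columns, and random subsets $R_i'\subset R_i$ and $C_j'\subset C_j$ of proportion $p$. Fix an outcome in which Lemma~\ref{lem:sample} holds for all the subgraphs used below, and each symbol has at most $3pd$ edges in $Q_1\cup Q_2$.

Take a set $\Gamma$ of $(1-2p)d/(1-1/m)\pm bm^2$ indices, divided equally among the \emph{types} $(i,j,l)\in[m]^2\times\mathbb Z_b$. We build one matching for each $\gamma\in\Gamma$. Below, $(i,j,l)$ is the type of $\gamma$, and $W_\gamma=R_i\cup C_j$.

\emph{Step 1.} For each $\gamma$, and each $e=rc\in Q_0$ that avoids $W_\gamma$ and has its symbol $s$ outside $S_l\cup S_{l+1}$, form the hyperedge $\{e,(r,\gamma),(c,\gamma),(s,\gamma)\}$. Let $\Delta=(1-2p)(1-1/m)(1-2/b)d$. Each $e\in Q_0$, and each pair $(v,\gamma)$ with $v$ a vertex outside $W_\gamma$, has degree $(1\pm\eta_1)\Delta$. Each $(s,\gamma)$ has degree at most $(1-\eps)d\leq\Delta$, and the codegrees are at most $\eta d$.

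A matching in this hypergraph gives edge-disjoint rainbow matchings $M_\gamma$, $\gamma\in\Gamma$. Call $(v,\gamma)$ a \emph{hole} if $v\notin W_\gamma\cup V(M_\gamma)$. By Corollary~\ref{cor:nibble}, we can make each of the following at most $\eta_2d$.
\begin{itemize}
\item The number of unused edges in $Q_0$ with a given symbol.
\item The number of holes $(v,\gamma)$ with $v$ given.
\item The number of holes $(v,\gamma)$ with $\gamma$ given and $v$ adjacent to a given vertex.
\item For given $\gamma$, the sum over the holes $(v,\gamma)$ of the number of edges at $v$ with a given symbol.
\end{itemize}

\emph{Step 2.} An \emph{option} for a hole $(v,\gamma)$ is an edge of $Q_1$ from $v$ to $R_i'\cup C_j'$ with its symbol in $S_l$. Each hole has at least $pd'/2$ options. Options for different holes \emph{conflict} if they are the same edge, or if they have the same index $\gamma$ and share a vertex or a symbol. Each option is in at most $4\eta_2d$ conflicts. By Haxell's theorem, we can choose an option for every hole with no conflicts. Add these edges to the matchings $M_\gamma$.

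\emph{Step 3.} The vertices now missed by $M_\gamma$ form a balanced set, obtained from $W_\gamma$ by deleting part of $R_i'\cup C_j'$. Let $H_{ijl}$ consist of the edges of $Q_2$ between $R_i$ and $C_j$ with symbols in $S_{l+1}$. These graphs are edge-disjoint, and in each a symbol has at most $2d/m^2=2bpd'$ edges.

Take the indices $\gamma$ in turn. Delete from $H_{ijl}$ the vertices of $M_\gamma$ and the edges used for earlier indices. There are at most $pd'$ indices of each type, so each remaining vertex loses at most $3pd'$ edges. What is left is a balanced $(d',O(p),O(p))$-expander. By Corollary~\ref{cor:regular} and Lemma~\ref{lem:rare}, it has a rainbow perfect matching, and this completes $M_\gamma$.

At most $4pd\leq\zeta d$ edges remain at each vertex and with each symbol.
\end{proof}

The next lemma plays the role of the cover-down step in iterative absorption (see~\cite{BKLO}).

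\begin{lemma}\label{lem:cover}
Let $\eta$ be negligible. Let $X\subset K_{n,n}$ be a vertex-disjoint union of balanced $(d,\eta,1-\eps)$-expanders $X_1,\dots,X_m$ with disjoint sets of symbols. Let $\mathcal P$ be a family of edge-disjoint rainbow matchings on $V(X)$, using no edges of $X$. Suppose each member of $\mathcal P$ has at most $\eta^{-1/4}$ edges and covers equally many rows and columns of each $X_i$. Suppose each vertex and each symbol occurs in at most $\eta d$ members.

Then there are at most $2\eta^{1/2}d$ edge-disjoint rainbow perfect matchings on $V(X)$, each a union of members of $\mathcal P$ and edges of $X$, which together use every member of $\mathcal P$.
\end{lemma}
\begin{proof}
Let $T=\lceil\eta^{1/2}d\rceil$. Give each member of $\mathcal P$ in turn an index in $[T]$, chosen uniformly among those not given to an earlier member that shares a vertex or symbol with it. At most $3\eta^{3/4}d\leq T/2$ indices are excluded.

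Fix a vertex $v$, and say a member \emph{kills} an edge $vu\in X$ if it contains $u$ or the symbol of $vu$. Each member kills at most $2\eta^{3/4}d$ of these edges, and each edge is killed by at most $2\eta d$ members. By \eqref{eq:chernoff}, we may assume that, for every $v$, the members with any one index kill at most $50\eta^{1/2}d$ edges at $v$.

Take the indices in turn. Delete from $X$ the vertices and symbols of the members with the current index, and all edges used earlier. Each $X_i$ becomes a balanced $(d,\eta^{1/3},1-\eps)$-expander, so has a rainbow perfect matching by Lemma~\ref{lem:almost}. Combine these matchings with the members.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:light}}

\begin{proof}[Proof of Theorem~\ref{thm:light}]
Let $H$ be the graph, and take $\eta\ll\eta_1\ll\eta_2\ll\eta_3\ll1/m$ with $m\in\mathbb N$. Take random equitable partitions $R_1,\dots,R_m$ of the rows and $C_1,\dots,C_m$ of the columns, with $|R_i|=|C_i|$. Place each symbol in $S_0$ with probability $\eps/2$, and otherwise in a uniformly random one of $S_1,\dots,S_m$. Define the following edge-disjoint subgraphs.
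\begin{itemize}
\item $X_i$ has the edges between $R_i$ and $C_i$ with symbols in $S_i$. Let $d_X=(1-\eps/2)d/m^2$.
\item $Y_i$ contains each edge between $R_i$ and $C_i$ with its symbol in $S_0$ independently with probability $m^{-3}$. Let $d_Y=\eps d/(2m^4)$.
\item $Z$ has, for all $i\neq j$, the edges between $R_i$ and $C_j$ with symbols in $S_i$. Let $d_Z=(m-1)d_X$.
\end{itemize}
Let $X=\bigcup X_i$ and $Y=\bigcup Y_i$. Lemma~\ref{lem:sample} applies to $X_i$ and $Y_i$. Given the vertex partitions, it also applies to $X\cup Z$ with $q=1$. Using (iii) for all pairs $(R_i,C_j)$, and Chernoff's bound for the symbols of $Y_i$, we can fix an outcome with the following properties.
\begin{itemize}
\item Each $X_i$ is a $(d_X,\eta^{1/6},1-\eps/3)$-expander.
\item Each $Y_i$ is a $(d_Y,\eta^{1/6},O(1/m))$-expander.
\item $Z$ is a $(d_Z,\eta^{1/6},1-\eps/3)$-expander.
\item $H_0=H-X-Y-Z$ is a $(d-d_X-d_Y-d_Z,\eta^{1/6},1-\eps/3)$-expander.
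\end{itemize}

Remove rainbow perfect matchings from $H_0$ by Lemma~\ref{lem:almost}, leaving at most $\eta_1d_Z$ edges at each vertex and with each symbol. Cover these edges by Lemma~\ref{lem:cover}, applied to $Z$ with single edges as the members of $\mathcal P$. Then apply Lemma~\ref{lem:almost} to the rest of $Z$. This leaves a graph $L\subset Z$ with at most $\eta_2d_X$ edges at each vertex and with each symbol.

Form a directed multigraph on $[m]$ with an arc $i\to j$ for each edge of $L$ between $R_i$ and $C_j$. As $L\cup X\cup Y$ is regular and $|R_i|=|C_i|$, each vertex has equal in- and out-degree. So the arcs decompose into directed cycles. Each cycle gives a matching of at most $m$ edges that covers equally many vertices of $R_i$ and $C_i$ for each $i$. It is rainbow because its symbols lie in different classes. Cover these matchings by Lemma~\ref{lem:cover}, applied to $X$.

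The remaining graph lies in $X\cup Y$ and is regular, with some degree $d^*\geq d_X/2$. For each $i$, apply Lemma~\ref{lem:almost} to what remains of $X_i$, leaving at most $\eta_3d_Y$ edges at each vertex and with each symbol. Together with $Y_i$, these edges form a regular graph on $R_i\cup C_i$ to which Lemma~\ref{lem:rare} applies. It decomposes into at most $2d_Y$ rainbow perfect matchings, which we call \emph{special}.

We now have $d^*$ rainbow perfect matchings of $R_i\cup C_i$ for each $i$. The special ones use symbols in $S_0\cup S_i$, and the others use only $S_i$. As $2md_Y\leq d^*$, we can combine them into $d^*$ perfect matchings of $H$, each containing at most one special matching. These are rainbow.
\end{proof}

\section{Decomposing bounded arrays}\label{sec:heavy}

Let $G\subset K_{n,n}$ be spanning and $d$-regular. A \emph{$k$-frame} in $G$ consists of weights $\xi:E(G)\to[0,k^2]$ and, for some of the symbols, a line called the \emph{owner} of that symbol, such that the following hold.
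\begin{enumerate}[label=\textbf{A\arabic*}]
\item\label{A1} Each line has total weight $(1\pm k^{-1/4})d$, and $\sigma_2(\xi)\leq(1-\log^{-2}n)d$.
\item\label{A2} If $\ell$ owns $s$, then every edge with symbol $s$ and positive weight contains $\ell$.
\item\label{A3} Each unowned symbol has weight at most $(1-\eps/4)d$ in total, and at most $k^{-1/4}d$ at each line.
\item\label{A4} Each owned symbol has an escape route, and each line lies on at most $k$ of these routes.
\end{enumerate}
Here an \emph{escape route} for $s_0$ consists of distinct lines $\ell_1,\dots,\ell_t$, where $t\leq\log^2n$ and $\ell_1$ owns $s_0$, together with a set $E_i$ of at least $n/k^3$ edges at $\ell_i$ for each $i\in[t]$. For $i<t$, the edges in $E_i$ must have a common symbol $s_i$, owned by $\ell_{i+1}$. The symbol of each edge in $E_t$ must differ from $s_{t-1}$, and must be either unowned or owned by an end of that edge.

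The next lemma is our counterpart of the random subhypergraph with `all or small' codegrees in~\cite{CCHMP}.

\begin{lemma}\label{lem:frame}
Let $(\log\log n)^2\leq\log k\leq(\log\log n)^3$ and $d\geq0.9n$. Let $G\subset K_{n,n}$ be spanning and $d$-regular, with at most $3n$ symbols, each on at most $(1-\eps)d$ edges. Then there is a random $k$-frame in $G$ with $\E\xi(e)=1\pm1/k$ for every $e\in E(G)$.
\end{lemma}

We will use dependent rounding, due to Gandhi, Khuller, Parthasarathy and Srinivasan~\cite{GKPS}.

\begin{theorem}\label{thm:GKPS}
Given weights $y_e\in[0,1]$ on the edges of a bipartite graph, there is a random subgraph that contains each edge $e$ with probability $y_e$ and has the following properties. Each degree is the weighted degree rounded up or down. For any set $A$ of edges with a common vertex, the probability that no edge of $A$ is chosen is at most $\prod_{e\in A}(1-y_e)$.
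\end{theorem}

\subsection{Hard-core matchings}

Given positive \emph{activities} $\alpha_e$ on the edges of a bipartite graph $K$, the \emph{hard-core matching} of $K$ takes each value $M$ with probability proportional to its weight $\prod_{e\in M}\alpha_e$. Any positive edge weights whose sum at each vertex is less than $1$ are the marginals of a hard-core matching (see~\cite{KK,RSW}). The weak dependence of these matchings was developed by Kahn and Kayll~\cite{KK} and Kahn~\cite{Kahn}, whose martingale method we follow in Claim~\ref{clm:conc}. The switching arguments below go back to Heilmann and Lieb~\cite{HL}. Write $Z_A$ for the total weight of the matchings of $K-A$.

\begin{lemma}\label{lem:hardcore}
Suppose the activities at each vertex of $K$ sum to at most $\Lambda$, and let $v\in V(K)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The hard-core matchings of $K$ and $K-v$ can be coupled so that their symmetric difference is a path starting at $v$, with expected length at most $\Lambda$.
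\item Deleting $v$ does not decrease the probability that a vertex in the other class is uncovered, and does not increase this probability for another vertex in the class of $v$.
\item For distinct $s,s',s''$ in the same class, $Z_{ss''}Z_{s'}\leq Z_{ss'}Z_{s''}+Z_{s's''}Z_s$.
\end{enumerate}
\end{lemma}
\begin{proof}
The matching of $K$ misses $v$ with probability at least $1/(1+\Lambda)$, and in that case we take the two matchings to be equal. If it contains $vu$, then the rest of it is the hard-core matching of $K-v-u$, which we couple with that of $K-v$ by induction. This proves (a). Apart from $v$, only the far end of the path is covered by exactly one of the matchings, and its class determines which one. This proves (b).

For (c), take matchings $M_1$ missing $s$ and $s''$, and $M_2$ missing $s'$. By parity, $s$ and $s''$ lie in different components of $M_1\cup M_2$. If $s'$ is not in the component of $s''$, exchange $M_1$ and $M_2$ on the components meeting $\{s,s'\}$. This gives a pair counted by $Z_{s's''}Z_s$. Otherwise, exchange them on the component of $s'$ and $s''$, which gives a pair counted by $Z_{ss'}Z_{s''}$. Both maps are injective and preserve the product of the weights.
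\end{proof}

\subsection{A random frame}

\begin{proof}[Proof of Lemma~\ref{lem:frame}]
Let $\lambda=\eps/4$, $J=\lceil\log^2k\rceil$ and $\delta=k^{-3J}=n^{-o(1)}$.

\medskip\noindent\textbf{Blocks.}
While some line $\ell$ has at least $d/k$ edges with the same symbol $s$ that are not yet in a block, make all these edges a \emph{block $B_{\ell s}$ of $\ell$}. Call the remaining edges \emph{light}. Each line has fewer than $d/k$ light edges with each symbol. An edge at $\ell$ is \emph{passive for $\ell$} if it lies in no block of $\ell$, so that it is light or lies in a block of its other end. Let $p_\ell d$ be the number of these edges, and call $\ell$ \emph{full} if $p_\ell\leq\lambda$.

Let $K$ be the bipartite graph between the lines and the symbols with an edge $\ell s$ for each block. Set
\[
x_{\ell s}=\frac{|B_{\ell s}|}{(1-\min\{p_\ell,\lambda\})d}\geq\frac1k,
\]
and write $x(v)$ for the sum of $x$ at a vertex $v$. Then $x(\ell)\leq1$ for every line, with equality for full lines. If $s$ has $j_s$ light edges, then
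\begin{equation}\label{eq:slack}
x(s)+j_s/d\leq(1-4\lambda)/(1-\lambda)\leq1-3\lambda.
\end{equation}
In particular, $K$ has maximum degree at most $k$.

Let $M$ be a hard-core matching of $K$ with marginals $(1-\delta)x$. By Lemma~\ref{lem:hardcore}(b), a line $\ell$ and a symbol $s$ are both uncovered with probability at least $3\lambda\delta$. Hence $\alpha_{\ell s}\leq x_{\ell s}/(3\lambda\delta)$, and we can take $\Lambda=n^{o(1)}$ in $K$ and in all its subgraphs.

Let $q_{\ell s}$ be the probability that the hard-core matching of $K-\ell$ misses $s$. By (b), $q_{\ell s}\geq3\lambda$. For $s\neq s'$, let $D_\ell(s,s')$ be the probability that it misses both $s$ and $s'$, divided by $q_{\ell s}q_{\ell s'}$, and let $D_\ell(s,s)=0$. Then $D_\ell$ is symmetric, it satisfies the triangle inequality by (c), and
\begin{equation}\label{eq:pair}
\P(\ell s\in M\text{ and }s'\text{ is uncovered})=(1-\delta)x_{\ell s}D_\ell(s,s')q_{\ell s'}.
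\end{equation}

\medskip\noindent\textbf{Weights.}
Independently, give each symbol $s$ at most one \emph{mark}, which is $\ell$ with probability $\lambda x_{\ell s}$. Call $s$ \emph{open} if it is uncovered and unmarked. By \eqref{eq:slack},
\begin{equation}\label{eq:open}
\P(s\text{ is open})\geq j_s/d+2\lambda.
\end{equation}
Start with $z_{\ell s}=\one[\ell s\in M]$. Suppose that $\ell$ is full, that $\ell s\in M$, and that at most $\log n$ symbols have mark $\ell$ (this last condition holds with high probability). Then, for each uncovered $s'$ with mark $\ell$, \emph{shift} the amount $\lambda/(q_{\ell s'}\log n)$ from $z_{\ell s}$ to $z_{\ell s'}$. Afterwards, $z_{\ell s}\geq2/3$ and $z_{\ell s'}\geq\lambda/\log n$.

By \eqref{eq:pair}, the expected amount shifted from $s$ to $s'$ is $(1-\delta)\lambda^2x_{\ell s}x_{\ell s'}D_\ell(s,s')/\log n$, up to an error $n^{-\omega(1)}$. This is symmetric in $s$ and $s'$, so $\E z_{\ell s}=(1\pm2\delta)x_{\ell s}$.

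If $\ell$ is full, let $\phi_\ell=1$. Otherwise, let $\phi_\ell$ be $\lambda/p_\ell$ if $\ell$ is covered, and $1/p_\ell$ if it is not. Then $\lambda\leq\phi_\ell\leq1/\lambda$ and $\E\phi_\ell=1+O(\delta)$. For an edge $e=\ell\ell'$ of $G$ with symbol $s$, let
\[
\xi(e)=\frac1{\nu_e}\cdot\begin{cases}\phi_{\ell'}z_{\ell s}/x_{\ell s}&\text{if }e\in B_{\ell s},\\ \phi_\ell\phi_{\ell'}\one[s\text{ is open}]&\text{if }e\text{ is light},\end{cases}
\]
where the constant $\nu_e$ is chosen so that $\E\xi(e)=1$. Note that $\nu_e=\Theta(1)$, so $\xi(e)=O(k)$, and $\xi(e)=O(1)$ if $e$ is light.

\medskip\noindent\textbf{Covering the full lines.}
Call $a:V(K)\to[0,\infty)$ \emph{spread} if $\max a=O(1/k)$ and $\sum a=O(1)$.

\begin{claim}\label{clm:repair}
There is a random matching $M^*$ of $K$ covering all full lines, with the following properties. At each vertex, $M$ and $M^*$ agree with probability at least $1-k^{-40}$. For each fixed spread function $a$, with high probability the vertices covered by exactly one of $M$ and $M^*$ have $a$-weight at most $k^{-1/2}$.
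\end{claim}
\begin{claimproof}
Given $M$, let $U$ be the set of uncovered full lines, and consider the following walk. From a symbol $s$, it moves to $\ell$ with probability $x_{\ell s}$, and dies with probability $1-x(s)\geq3\lambda$. From a covered line it moves along $M$, and at an uncovered line it stops. Let $\theta_v$ be the probability that the walk from $v$ stops in $U$. Thus $\theta_s=\sum_\ell x_{\ell s}\theta_\ell$, and $\theta_\ell=\theta_s$ if $\ell s\in M$. Let
\[
y_{\ell s}=(1-\theta_\ell)\one[\ell s\in M]+\theta_\ell x_{\ell s}.
\]
The sum of $y$ is $1$ at each covered symbol, $\theta_s$ at each uncovered symbol $s$, $1$ at each full line, and at most $1$ at the other lines.

Give each line $\ell$ a new neighbour $\hat\ell$, weighting the new edge to bring the sum at $\ell$ to $1$. Join a new vertex $o$ to all symbols and all vertices $\hat\ell$, with weights bringing their sums to $1$. Apply Theorem~\ref{thm:GKPS}, and let $M^*$ consist of the chosen edges of $K$. This matching covers all full lines and, given $M$, it differs from $M$ at $v$ with probability at most $\theta_v$.

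The walk takes more than $2J$ steps with probability at most $(1-3\lambda)^J\leq k^{-50}$. The probability that $U$ meets the ball of radius $2J$ about $v$ in $K$ is at most $2\delta k^{2J}$. Hence $\E\theta_v\leq k^{-40}$, which gives the first property.

For the second, start mass $a(v)$ at each $v$ and let it follow the walk. The transition probabilities into any vertex sum to at most $1$, so the mass arriving at a vertex in any one step is at most $\max a$. Thus the mass stopping at $u$ within $2J$ steps is at most $b(u)$, defined as the smaller of $(2J+1)\max a$ and the $a$-weight of the ball of radius $2J$ about $u$. The function $b$ does not depend on $M$, and $\sum b=O(k^{2J})$. By Lemma~\ref{lem:hardcore}(b), $\P(A\subset U)\leq\delta^{|A|}$ for every set $A$. So \eqref{eq:chernoff} gives that, with high probability,
\[
\sum_va(v)\theta_v\leq b(U)+O(k^{-50})=O(J\log^2n/k).
\]
Now fix such an $M$. A vertex outside $U$ covered by exactly one of $M$ and $M^*$ is either a symbol $s$ that becomes covered or a line $\ell$ that becomes uncovered. These events occur exactly when $os$, respectively $o\hat\ell$, is not chosen. So \eqref{eq:chernoff} applies to them by Theorem~\ref{thm:GKPS}. As $\theta=1$ on $U$, the second property follows.
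\end{claimproof}

For a function $F$ of a matching of $K$ and the marks, write $F$ for its value at $M$ and $F^*$ for its value at $M^*$. Constants such as $\nu_e$ and $q_{\ell s}$ are left unchanged. Our frame will be $\xi^*$. A line $\ell$ owns $s$ if $z^*_{\ell s}>0$, and \ref{A2} is then immediate.

Call $F$ \emph{$c$-Lipschitz} if adding one edge to the matching, or changing one mark, changes it by at most $c$. Call $F$ \emph{smooth} if it is a function of the set of uncovered vertices and the marks, defined for all sets, such that changing the status or mark of $v$ changes it by at most $a(v)$, for some spread $a$.

\begin{claim}\label{clm:conc}
With high probability, $F=\E F\pm cn^{2/3}$ if $F$ is $c$-Lipschitz, and $F=\E F\pm k^{-1/3}$ if $F$ is smooth.
\end{claim}
\begin{claimproof}
Reveal the marks, and then reveal $M$ one vertex at a time, in decreasing order of $a$ in the smooth case. Suppose we reach a vertex $v$ whose status is unknown, and let $K'$ be the graph induced by all such vertices. If $v$ is uncovered, the rest of $M$ is the hard-core matching of $K'-v$. If $vu\in M$, it is that of $K'-v-u$. By Lemma~\ref{lem:hardcore}(a), the conditional expectations of $F$ in these two cases differ by at most $c(1+\Lambda)$ if $F$ is $c$-Lipschitz. If $F$ is smooth, they differ by at most $3a(v)$, since the coupled sets of uncovered vertices differ in at most three vertices of $K'$. Now apply Azuma's inequality, using $\Lambda=n^{o(1)}$ and $\sum a^2=O(1/k)$ respectively.
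\end{claimproof}

By Markov's inequality, $|M\triangle M^*|\leq nk^{-20}$ with probability at least $1-k^{-10}$. Thus, with probability at least $1-2k^{-10}$, all the polynomially many functions considered below satisfy
\begin{equation}\label{eq:star}
F^*=\E F\pm2cnk^{-20}\ \text{ if $F$ is $c$-Lipschitz},\qquad F^*=\E F\pm2k^{-1/3}\ \text{ if $F$ is smooth}.
\end{equation}
We condition the frame on this event, though $\E$ continues to denote unconditioned expectation. Each $\xi(e)$ is $O(k)$ and depends on the matching at only $O(k)$ vertices, so the conditional expectation of $\xi^*(e)$ is $1\pm1/k$. It remains to deduce \ref{A1}, \ref{A3} and \ref{A4} from \eqref{eq:star}.

\begin{claim}\label{clm:sums}
Under $\xi^*$, each line has weight $(1\pm k^{-1/4})d$, the passive edges of each line that is not full have weight at least $\lambda d/2$, and \ref{A3} holds.
\end{claim}
\begin{claimproof}
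Let $Q$ be a block $B_{\ell s}$ or the set of passive edges for $\ell$, and let $\rho_Q$ be $z_{\ell s}/x_{\ell s}$ or $\phi_\ell$ respectively. Taking this factor out of the definition of $\xi$, write $\xi(Q)=\rho_QF_Q$. If $Q$ is a block, then $F_Q$ is $O(1)$-Lipschitz. Otherwise, $F_Q$ is an $O(k^2)$-Lipschitz function, from the edges in blocks of other lines, plus $d$ times a smooth function, from the light edges. So $F_Q^*$ is within $r_Q$ of $\E F_Q$, as is $F_Q$ with high probability, where $r_Q=O(dk^{-20})$ for blocks and $r_Q=O(dk^{-1/3})$ otherwise.

Since $|Q|=\E(\rho_QF_Q)$ and $\E\rho_Q=1+O(\delta)$, it follows that $F_Q^*=|Q|+O(r_Q)$. As $M^*$ covers all full lines, $\sum_Q\rho_Q^*|Q|=d$ at every line. Also, $\rho_Q^*$ sums to at most $k$ over the blocks of $\ell$. This gives the first two statements.

An unowned symbol $s$ has weight only on light edges, so it has weight $O(d/k)$ at each line. The weight of its light edges has the form $\one[s\text{ is open}]F_s$, where $F_s/d$ is smooth. The same argument and \eqref{eq:open} give $F_s^*=j_s/\P(s\text{ is open})+O(dk^{-1/3})\leq(1-\lambda)d$.
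\end{claimproof}

\begin{claim}\label{clm:gap}
$\sigma_2(\xi^*)\leq(1-\log^{-2}n)d$.
\end{claim}
\begin{claimproof}
For a real function $f$ on the lines and an edge $e=\ell\ell'$, write $\nabla_e=(f(\ell)-f(\ell'))^2$, and let $\mathcal E(f)=\sum_e\xi^*(e)\nabla_e/d$. Call a quadratic form in $f$ \emph{controlled} if, for all $f$, it is at most $O(\log n)\mathcal E(f)+k^{-\Omega(1)}\|f\|^2$.

It suffices to show that $\sum_{e\in E(G)}\nabla_e/d$ is controlled. Indeed, $\sigma_2(G)\leq n-d\leq d/2$, so this form is at least $\|f\|^2/2$ when $f$ has sum zero. Then $\mathcal E(f)=\Omega(\|f\|^2/\log n)$ for all such $f$, and the claim follows from Claim~\ref{clm:sums} and the min-max principle.

We will use the following consequence of \eqref{eq:star}. Suppose each line $\ell$ has a quadratic form $\Psi_\ell$, determined by the matching and the marks at $\ell$ and its neighbours in $K$. Suppose its diagonal coefficients are $O(k/n)$ and its other coefficients are $O(k^3/n^2)$. One edge or mark affects $O(k)$ of these forms, so applying \eqref{eq:star} to each coefficient of their sum gives
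\begin{equation}\label{eq:forms}
\sum_\ell\Psi_\ell^*(f)=\E\sum_\ell\Psi_\ell(f)\pm k^{-10}\|f\|^2\qquad\text{for all }f.
\end{equation}

\emph{Step 1: selected blocks.} Let $f_{\ell s}$ and $V_{\ell s}$ be the mean and variance of $f$ over the other ends of the edges in $B_{\ell s}$. This block contributes $\Omega(z_{\ell s}^*)((f(\ell)-f_{\ell s})^2+V_{\ell s})$ to $\mathcal E(f)$. So the first two of the forms
\begin{equation}\label{eq:three}
\sum_{\ell s\in M^*}(f(\ell)-f_{\ell s})^2,\qquad\sum_{\ell s\in M^*}V_{\ell s},\qquad\sum_{\ell s\in E(K)}x_{\ell s}V_{\ell s}
\end{equation}
are controlled, and by \eqref{eq:forms} so is the third.

\emph{Step 2: light edges.} Let $N$ be the $n\times n$ matrix with entry $\one[s\text{ is open}]-\P(s\text{ is open})$ at each light edge with symbol $s$, and zeros elsewhere. Any signed sum of the entries of $N/d$ along a line is smooth with mean zero. For a row $r$, and a suitable choice of signs, we therefore have
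\[
\sum_{r'}|\E(NN^T)_{rr'}|=\sum_c\E\Big(N_{rc}\sum_{r'}\pm N_{r'c}\Big)=O(ndk^{-1/3}).
\]
Each entry of $NN^T/d$ is also smooth. By \eqref{eq:star}, the absolute row sums of $N^*(N^*)^T$ are then $O(d^2k^{-1/3})$, and so $\|N^*\|=O(dk^{-1/6})$. The line sums of $N^*$ are $O(dk^{-1/3})$, so $|\sum_eN_e^*\nabla_e|/d=O(k^{-1/6})\|f\|^2$. Light edges with open symbols have weight $\Omega(1)$. By \eqref{eq:open}, it follows that $\sum_{e\text{ light}}\nabla_e/d$ is controlled.

In the next two steps we define, for each line $\ell$, a non-random linear form $g_\ell$ in $f$ with coefficients $O(k/n)$, and show that $\sum_\ell(f(\ell)-g_\ell)^2$ is controlled.

\emph{Step 3: full lines.} In this step $\ell$ ranges over the full lines. Let $g_\ell=\sum_sx_{\ell s}f_{\ell s}$. By \eqref{eq:pair}, $\sum_{s''}x_{\ell s''}D_\ell(s,s'')\geq\P(s\text{ is uncovered})-\delta\geq2\lambda$ for each $s$. The triangle inequality then shows that, for all $s$ and $s'$, either $D_\ell(s,s')\geq\lambda$ or
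\[
\sum_{s''}x_{\ell s''}\min\{D_\ell(s,s''),D_\ell(s',s'')\}\geq\lambda.
\]
In the second case, average the inequality $(f_{\ell s}-f_{\ell s'})^2\leq2(f_{\ell s}-f_{\ell s''})^2+2(f_{\ell s'}-f_{\ell s''})^2$ over $s''$ with these weights. This gives
\begin{align*}
\sum_sx_{\ell s}(f_{\ell s}-g_\ell)^2&=\frac12\sum_{s,s'}x_{\ell s}x_{\ell s'}(f_{\ell s}-f_{\ell s'})^2\\
&\leq\frac3\lambda\sum_{s,s'}x_{\ell s}x_{\ell s'}D_\ell(s,s')(f_{\ell s}-f_{\ell s'})^2.
\end{align*}
Let $\Psi_\ell$ be the sum of $(f_{\ell s}-f_{\ell s'})^2$ over the shifts $s\to s'$ made at $\ell$. By \eqref{eq:pair}, the last expression is at most $O(\E\Psi_\ell)+n^{-\omega(1)}\|f\|^2$. There are at most $\log n$ shifts at $\ell$, each of amount at least $\lambda/\log n$, so $\sum_\ell\Psi_\ell^*=O(\log n)\mathcal E(f)$ by the estimate in Step 1.

By \eqref{eq:forms}, $\sum_{\ell,s}x_{\ell s}(f_{\ell s}-g_\ell)^2$ is therefore controlled. By \eqref{eq:forms} again, so is $\sum_{\ell s\in M^*}(f_{\ell s}-g_\ell)^2$. As $M^*$ covers every full line, \eqref{eq:three} now shows that $\sum_\ell(f(\ell)-g_\ell)^2$ is controlled.

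\emph{Step 4: the other lines.} Suppose $\ell$ is not full, and let $e=\ell\ell'$ be passive for $\ell$. If $e$ is light, set $h_e=f(\ell')$ and $w_e=1$. If $e\in B_{\ell's}$, set $h_e=f_{\ell's}$ and $w_e=\one[\ell's\in M]/x_{\ell's}$. Let $g_\ell$, $W_\ell$ and $\tilde g_\ell$ be the averages of $h_e$, $w_e$ and $w_eh_e$ over the at least $\lambda d$ such edges.

The function $W_\ell$ is $O(k/n)$-Lipschitz, and each coefficient of $\tilde g_\ell$ is $O(k^2/n^2)$-Lipschitz. Hence $W_\ell^*=1\pm k^{-10}$, and the coefficients of $\tilde g_\ell^*-g_\ell$ are $O(k^{-10}/n)$. By the Cauchy--Schwarz inequality,
\[
(W_\ell^*f(\ell)-\tilde g_\ell^*)^2\leq O(1/d)\sum_ew_e^*(f(\ell)-h_e)^2.
\]
Summed over $\ell$, the right side is $O(\sum_{e\text{ light}}\nabla_e/d+\sum_{\ell's\in M^*}V_{\ell's})$, which is controlled by Steps 1 and 2. Thus $\sum_\ell(f(\ell)-g_\ell)^2$ is controlled over these lines as well.

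\emph{Step 5: all blocks.} By Steps 3 and 4 and \eqref{eq:three}, the form $\sum_{\ell s\in M^*}(g_\ell-f_{\ell s})^2$ is controlled. By \eqref{eq:forms}, so is $\sum_{\ell s}x_{\ell s}(g_\ell-f_{\ell s})^2$, and hence so is $\sum_{\ell s}x_{\ell s}((f(\ell)-f_{\ell s})^2+V_{\ell s})$. This last form bounds the sum of $\nabla_e/d$ over all edges in blocks. With Step 2, this proves the claim.
\end{claimproof}

\noindent\textbf{Escape routes.}
It remains to prove \ref{A4}. Start an independent walk at each owned symbol. While the current symbol is matched by $M^*$ to a full line $\ell$, move to $s'$ with probability $x_{\ell s'}$. By \eqref{eq:slack} and induction, the expected number of walks at any given symbol at time $j$ is at most $(1-3\lambda)^j$. So we can fix walks which all stop within $(\log^2n)/2$ steps, such that each symbol is visited by at most $\log^2n$ of them.

Erase the loops from the walk starting at $s_0$, to get distinct symbols $s_0,\dots,s_j$. For $i\in[j]$, let $\ell_i$ be the full line matched to $s_{i-1}$, and let $E_i=B_{\ell_is_i}$. If $s_j$ is unowned, this is an escape route. Otherwise, let $\ell$ be the owner of $s_j$, and finish as follows.
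\begin{itemize}
\item If $\ell$ is not full, append $\ell$, with the set of its passive edges of positive weight. There are $\Omega(d/k)$ of these by Claim~\ref{clm:sums}.
\item If $\ell$ is full and not among $\ell_1,\dots,\ell_j$, append $\ell$, with its block selected by $M^*$. This block does not have symbol $s_j$, as the walk stopped there.
\item If $\ell=\ell_i$, end the route at $\ell_i$ and replace $E_i$ by $B_{\ell s_j}$.
\end{itemize}
In each case we get an escape route, each of whose lines owns a symbol of the walk. A line owns at most $1+\log n$ symbols, so it lies on at most $k$ routes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Given a $k$-frame in a $d$-regular graph as in Lemma~\ref{lem:frame}, and $p=n^{-o(1)}$ with $p\leq k^{-2}$, form a \emph{$p$-sample} as follows. Keep each edge $e$ independently with probability $p\xi(e)$. Then give each kept edge with an owned symbol a new symbol of its own. By \ref{A1}, \ref{A3}, Chernoff's bound and the matrix Bernstein inequality, a $p$-sample is a $(pd,k^{-1/5},1-\eps/5)$-expander with high probability. By \ref{A2}, its rainbow matchings are also rainbow with the original symbols.

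\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat $(1-2\eps)n$-bounded arrays with $\eps\leq1/10$. By repeatedly merging two symbols with at most $0.4n$ cells each, we may assume there are at most $3n$ symbols. Let
\[
k=\exp((\log\log n)^2),\qquad k_1=\exp((\log\log n)^3),\qquad D=\lceil n/k^{20}\rceil.
\]
Use Lemma~\ref{lem:frame} to fix a $k$-frame in $K_{n,n}$, and fix a $k^{-3}$-sample $F_0$ of it which is an $(n/k^3,k^{-1/5},1-\eps/5)$-expander. Call a matching \emph{closed} if it is rainbow with the original symbols and covers the owner, in this frame, of each of its owned symbols.

\emph{Reserving edges.} For each owned symbol we reserve $2D$ \emph{copies} of its escape route. A copy is a matching $\{e_1,\dots,e_t\}$ with $e_i\in E_i$ for each $i$, and all the copies are to be edge-disjoint.

To find them, select each edge of $K_{n,n}$ with probability $k^{-15}$, and assign each selected edge to a random one of its ends. With high probability, each line and each symbol has at most $2n/k^{15}$ selected edges, and each set $E_i$ has at least $n/(4k^{18})$ edges assigned to $\ell_i$. By \ref{A4}, each line needs at most $2kD$ of its assigned edges in total. Each choice must also avoid at most $2\log^2n$ vertices. So the copies can be chosen greedily. Let $R$ be their union.

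By Corollary~\ref{cor:regular}, there is some $F\subset F_0-R$ for which $F\cup R$ is regular and $F$ is an $(n/k^3,\eta,1-\eps/5)$-expander, for some negligible $\eta\geq1/k$.

\emph{Almost decomposing the rest.} The graph $G=K_{n,n}-F-R$ is $d$-regular for some $d=(1-o(1))n$, and each symbol has at most $(1-\eps)d$ edges in it. Let $T=\lceil k_1^{10}\rceil$, and take $T$ independent $k_1$-frames $\xi_1,\dots,\xi_T$ in $G$ from Lemma~\ref{lem:frame}. By Chernoff's bound, we may assume that $\sum_j\xi_j(e)=(1\pm2/k_1)T$ for every edge $e$.

Let $p=((1+2/k_1)T)^{-1}$. Independently, place each edge $e$ in at most one of $G_1,\dots,G_T$, choosing $G_j$ with probability $p\xi_j(e)$. Each $G_j$ is then a $p$-sample of $\xi_j$. With high probability, all of them are expanders as above, and at most $5n/k_1$ edges are unplaced at each line and with each symbol.

Apply Lemma~\ref{lem:almost} to each $G_j$ with $\zeta=k^{-30}$, noting that $k_1^{-1/5}\ll\zeta$. This leaves at most $\zeta pd$ edges of $G_j$ at each line. The same bound holds for each original symbol, by \ref{A2} if it is owned in $\xi_j$. Thus we have removed rainbow perfect matchings from $G$ to leave a graph $L$ with at most $D$ edges at each line and with each symbol.

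\emph{Partitioning $L\cup R$ into closed matchings.} Take a copy $\{e_1,\dots,e_t\}$ of the route for $s_0$. The symbols $s_0,\dots,s_{t-1}$ have distinct owners $\ell_1,\dots,\ell_t$, and by the condition on $E_t$ the symbol of $e_t$ is none of them. Hence $\{e_i,\dots,e_t\}$ is closed for each $i\in[t]$.

Now take each $e\in L$ in turn, and let $s_0$ be its symbol. If $s_0$ is unowned, then $\{e\}$ is closed. Otherwise, choose an unused copy for $s_0$ that $e$ meets in no vertex other than possibly $\ell_1,\dots,\ell_t$. This is possible, as fewer than $D$ copies have been used and, by edge-disjointness, the condition excludes at most $2t$ more. If $e$ contains no $\ell_i$, then $\{e,e_1,\dots,e_t\}$ is closed. If it does, take the least $i$ with $\ell_i\in e$, and use the two closed matchings $\{e,e_1,\dots,e_{i-1}\}$ and $\{e_i,\dots,e_t\}$.

Together with the unused copies, this partitions $L\cup R$ into a family $\mathcal P$ of closed matchings. Each has at most $1+\log^2n$ edges, and each line and each symbol occurs in at most $3n/k^{15}$ of them.

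\emph{Finishing.} Apply Lemma~\ref{lem:cover} to $F$ and $\mathcal P$, where $F$ carries its new symbols and $\mathcal P$ its original ones. The resulting perfect matchings are rainbow with the original symbols. Indeed, if $\ell$ owns $s$, then all edges of $F$ with original symbol $s$ contain $\ell$. So a matching uses at most one of them, and it uses none if it contains a closed matching in which $s$ appears.

We have removed only perfect matchings from $K_{n,n}$, and have covered every edge outside $F$. The remaining graph is therefore regular, and it is obtained from $F$ by deleting a negligible proportion of the edges at each line. Theorem~\ref{thm:light}, with $\eps/6$ in place of $\eps$, decomposes it into rainbow perfect matchings. This completes the decomposition.
\end{proof}

\end{document}
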